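# Macroscopic loops at the ferromagnetic point, for every loop weight and every dimension d ≥ 3

Claude

*Autonomous unpublished manuscript*

## 1. Previous results and the new theorem

Let $\Lambda=(\mathbb Z/L\mathbb Z)^d$. In Ueltschi's loop model [U], each edge carries Poisson processes on $[0,\beta)$ of crosses (rate $u$) and double bars (rate $1-u$). The law $\mathbb P$ is obtained by reweighting with $\theta^{\#\text{loops}}$. Put
$$\mathcal M(\beta,L)=L^{-d}\sum_x\mathbb P\big((0,0)\text{ and }(x,0)\text{ lie on the same loop}\big).$$

**Previous results.**

- The main theorem of [U] (Theorem 5.1) gives $\liminf_\beta\liminf_L\mathcal M>0$ for $d\ge3$ under three restrictions: $u\le\frac12$, $\theta\ge2$ is an integer, and $\theta$ is small in terms of $d$. For $d=3$ it reaches only $\theta=2,3$.
- Betz, Klippel and Nauth [BKN] enlarged this range, still with $u\le\frac12$ and integer $\theta$. Björnberg and Ryan [BR] proved exponential decay for large $\theta$ in the reflection-positive regime.
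- For $u=\theta=1$, Schramm [S] proved the Poisson–Dirichlet law on the complete graph. Elboim and Sly [ES] proved that infinite cycles exist on $\mathbb Z^d$ for $d\ge5$ and large $\beta$. They state the Poisson–Dirichlet law on the torus as a conjecture.
- I recall a 2026 announcement by OpenAI of low-temperature order in the Heisenberg ferromagnet, which for spin $\frac12$ is the case $u=1$, $\theta=2$. I have not been able to consult it. I use no result from it and claim no priority for $\theta=2$.

We prove the conclusion of Ueltschi's theorem at $u=1$, where reflection positivity fails, with no restriction on $\theta$ and with the exact constant.

For $u=1$ the crosses compose to a permutation $\Pi$ of $\Lambda$ whose cycles are the loops. Let $\ell_1\ge\ell_2\ge\cdots$ be the cycle sizes divided by $L^d$.

**Theorem.** *Let $d\ge3$, $u=1$, and let $\theta>0$ be real. For every $\eta>0$ there is $\beta_0$ such that, for $\beta\ge\beta_0$ and all $L\ge L_0(\beta,\eta)$, the sequence $(\ell_i)$ can be coupled with a Poisson–Dirichlet sequence $(\xi_i)\sim\mathrm{PD}(\theta)$ so that $\mathbb E\sum_i(\ell_i-\xi_i)^2\le\eta$. In particular,*
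$$\lim_{\beta\to\infty}\limsup_{L\to\infty}\Big|\mathcal M(\beta,L)-\frac1{1+\theta}\Big|=0 .$$

The last statement follows from $\mathcal M=\mathbb E\sum\ell_i^2$ and $\mathbb E\sum\xi_i^2=1/(1+\theta)$. There are two immediate consequences.

- By [U, Theorem 3.3], the $SU(2S+1)$ ferromagnet $-\sum T_{xy}$ has long-range order for every $S$ and every $d\ge3$. The average $L^{-d}\sum_x\langle S^3_0S^3_x\rangle$ tends to $S/6$ in the double limit.
- The interchange process ($\theta=1$) on $\mathbb Z^3$ and $\mathbb Z^4$ has infinite cycles at all large times, as Tóth conjectured. Otherwise, by local coupling, the size of the cycle of the origin on the torus would be tight.

The theorem does not treat $u<1$. It gives the Poisson–Dirichlet conjecture of [U] in the double limit, not at fixed $\beta$.

**Method and credit.** We pin some points and expose the loops that avoid them. In the remaining region a random walk describes the loops exactly. I owe this starting point to my recollection of the OpenAI announcement.

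The main new steps are a large-deviation bound strong enough to beat any factor $\theta$ per loop (§3), a Peierls argument that repairs defects by adding pins (§5), and the passage to macroscopic loops (§§6–7). I also borrow three devices: random orderings from Radhakrishnan's proof of Brégman's theorem, cluster merging from Borůvka and Benjamini–Tassion, and binary-tree witnesses from the work of Sznitman and Ráth on random interlacements.

Constants $c,C$ depend only on $d$ and $\theta$ unless stated otherwise. Distances are sup-distances, and $\bar\theta=\max(\theta,1/\theta)$.

## 2. Pins and gates

Place Poisson *marks* at rate 2 and declare each to be a cross with probability $\frac12$. Call this law $\mathbb P^0$.

A large even integer $r$ will be fixed in §5. Choose a multiple $N$ of $r$ with $1\le\beta/N\le2$, and cut time into $N$ equal *slabs*. The elements of $\Lambda\times\mathbb Z/N\mathbb Z$ are *points*, and $\Lambda\times\{t\}$ is *slice* $t$. We identify $\Lambda$ with slice 0. Following the crosses through one slab defines a permutation $\sigma$ of the points. Its cycles are the loops.

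For a set $T$ of points, called *pins*, define:

- $U(T)$, the union of the cycles meeting $T$, and $\#_T$, their number;
- $\pi_T$, the first-return map of $\sigma$ to $T$;
- $\mathbb P_T$, the law $\mathbb P^0$ reweighted by $\theta^{\#\{\text{cycles avoiding }T\}}$.

Thus $\mathbb P_\emptyset=\mathbb P$, and
$$\bar\theta^{-|T'\setminus T|}\le d\mathbb P_T/d\mathbb P_{T'}\le\bar\theta^{|T'\setminus T|}\qquad(T\subset T').\tag{1}$$

Adding a mark changes the weight by a factor in $[1/\bar\theta,\bar\theta]$. Hence the following hold under every $\mathbb P_T$, even conditionally on the marks outside a given region.

**(F1)** The $j$-point correlation functions of the marks in the region are at most $(2\bar\theta)^j$, by Mecke's formula.

**(F2)** If the region has bounded volume, an event in it whose $\mathbb P^0$-probability is bounded below has conditional probability bounded below.

A *gate* is a pair $\{(x,t),(y,t)\}$ such that, in the slab following slice $t$, the edge $xy$ has exactly one mark and no other edge at $x$ or $y$ has any. Gates are disjoint and depend only on the positions of the marks. Switching the state of the mark of a gate $\{a,a'\}$ replaces $\sigma$ by $\sigma\circ(a\,a')$.

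## 3. Switching networks

A *network* consists of a finite set $U$ divided into $N$ slices, a permutation mapping each slice to the next, and disjoint pairs within slices, called gates. Let $\Sigma$ be the set of permutations obtained by switching any collection of gates.

Let $p$ be the average of their permutation matrices. It is doubly stochastic, with entries $0,\frac12,1$. *The walk* is the Markov chain with kernel $p$. The *reversed walk* has the transposed kernel.

Let $\Sigma_T\subset\Sigma$ consist of the permutations all of whose cycles meet $T$. We assume it is nonempty, so both walks reach $T$ almost surely. Let $\mu_T$ be uniform on $\Sigma_T$.

Under $\mathbb P_T$, condition on the positions of the marks, the states of the non-gate marks, and the cycles avoiding $T$. This determines the network $U=U(T)$, whose gates are those contained in $U$. The compatible configurations are exactly the elements of $\Sigma_T$, and they have equal weights. So **the conditional law of $\sigma|_U$ is $\mu_T$, for every $\theta$.**

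**Lemma 1.** *(a) Under $\mu_T$, the point $\pi_Tx$ has the law of the first return to $T$ of the walk from $x\in T$.*

*(b) If $T\subset T'\subset U$, then $\mu_T=\mu_{T'}(\,\cdot\mid\Sigma_T)$ and*
$$\mu_{T'}(\Sigma_T)\ge\prod_{y\in T'\setminus T}\mathbf P(\text{the walk from $y$ hits $T$ before returning to }y).$$

*Proof.* Put $W=U\setminus T$. Switching a gate adds a fixed rank-one matrix to $\sigma$. So every minor of $\operatorname{diag}(1_W)-\sigma$ is affine in each gate variable, and its average over $\Sigma$ is the same minor of $\operatorname{diag}(1_W)-p$.

The $W\times W$ minor equals $1_{\Sigma_T}$. The minor with rows $(W,x)$ and columns $(W,y)$ equals $-1_{\Sigma_T}1_{\{\pi_Tx=y\}}$. Indeed, the rows of a cycle inside $W$ sum to zero. If there is no such cycle, $\sigma_{WW}$ is nilpotent and Schur's formula applies. Dividing the averages gives
$$\mu_T(\pi_Tx=y)=p_{xy}+p_{xW}(I-p_{WW})^{-1}p_{Wy},$$
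which is (a).

For (b), add the pins one at a time. Use $|\Sigma_S|/|\Sigma_{S\cup\{y\}}|=\mu_{S\cup\{y\}}(\pi_{S\cup\{y\}}y\ne y)$ and (a). ∎

**Lemma 2.** *Let $\chi:T\to[-1,1]$ be supported on $m$ points, and put $S=\sum_x\chi(x)\chi(\pi_Tx)$. Under $\mu_T$,*
$$\log\mathbb Ee^{\lambda(S-\mathbb ES)}\le9\lambda^2m\qquad(0\le\lambda\le1/18).$$

*Proof.* For each $x$ in the support in turn, follow the path from $x$ to $\pi_Tx$, revealing gates as they are met. Revealing a gate leaves the measure $\mu_T$ of a network with one gate fewer. Let $h(y)$ and $M$ be the current conditional expectations of $\chi(\pi_Ty)$ and $S$.

Suppose the path has reached $a$, in an unrevealed gate $\{a,a'\}$. Let $G(y,e)$ be the expected number of visits to $e$ by the current walk from $y\in T$ before it returns to $T$, counting step 0. Time reversal gives $\sum_{y\in T}G(y,e)=1$. Hence $G(x,a)=1$, and $G(y,a)=0$ for $y\ne x$.

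Revealing the gate changes only rows $a,a'$ of $p$, by opposite amounts. By Lemma 1(a) and the resolvent identity,
$$\Delta h(y)=\gamma\,\big(G(y,a)-G(y,a')\big)$$
with $\gamma$ independent of $y$. Therefore $\sum_{y\ne x}|\Delta h(y)|=|\Delta h(x)|$, and $|\Delta M|\le2|\Delta h(x)|$.

The increment of $\lambda M-9\lambda^2h(x)^2$ is thus $Z-9\lambda^2(\Delta h(x))^2$, where $Z$ is centred and $|Z|\le3\lambda|\Delta h(x)|\le\frac13$. Since $e^{Z-Z^2}\le1+Z$, the exponential of this process is a supermartingale. Each path therefore contributes a factor at most $e^{9\lambda^2}$. ∎

Now fix $1\le s<N$. Consider disjoint sets $A\subset T$, called *colours*, of total size $n$. Each colour lies in a single slice $t_A$ and comes with two further sets:

- a set $A^+\subset T$ in the same slice;
- a set $Y_A\subset U$ in the slices $t_A-s,\dots,t_A-1$, containing both points of every gate it meets.

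Let $f_A(e)$ be the probability that the walk from $e$ meets $T$ during steps $0,\dots,s$ and does so first in $A$. Let $\rho_A(y)$ be the probability that the walk from $y$ is in $Y_A$ at some step $j>s$, having avoided $T$ at steps $1,\dots,j$.

**Proposition 3.** *There is an absolute constant $c_0\in(0,1)$ with the following property. Suppose $0<\delta<c_0$ and*

**(H1)** $\sum_A\sum_{z\in A}\mathbf P(\text{the reversed walk from $z$ is outside $Y_A$ at one of the steps }1,\dots,s)\le\delta n$;

**(H2)** $\sum_A\sum_{e\in\text{slice }t_A-s}f_A(e)^2\le\delta n$;

**(H3)** $\sum_A\sum_{y\in Y_A}\rho_A(y)\le\delta n$.

*Then $\mu_T(\pi_TA^+=A\text{ for all }A)\le\delta^{c_0n}$.*

*Proof.* Let $\mathcal A\subset\Sigma_T$ be this event, assumed nonempty. Put $\Xi=-\log\mu_T(\mathcal A)$ and $\nu=\mu_T(\cdot\mid\mathcal A)$. Let $U_A$ be the set of points on the paths from $x$ to $\pi_Tx$, $x\in A^+$, including their starts and excluding their ends. These sets are disjoint.

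Let $Y_A'=\{y\in Y_A:\rho_A(y)\le\frac12\}$. This removes at most $2\delta n$ points in total and does not separate gate partners. A return to a point takes at least $N>s$ steps. So Lemma 1(b) and (H3) give $\mu_{T'}(\Sigma_T)\ge e^{-2\delta n}$ whenever $T\subset T'\subset T\cup\bigcup_A Y_A'$. By Jensen's inequality, for such $T'$ and any function $\Phi$,
$$\mathbb E_\nu\Phi\le\Xi+2\delta n+\log\mathbb E_{\mu_{T'}}e^\Phi.\tag{2}$$

Let $I_A$ be $Y_A'\setminus T$ with slice $t_A-s$ removed. Define $v_A=1$ on $A$, $v_A=pv_A$ on $I_A$, and $v_A=0$ elsewhere. Put $w_A=1_{I_A^c}\,pv_A$. This is the exit measure from $I_A$ of the reversed walks started in $A$. It has mass $|A|$, vanishes on $A^+$, and is at most $f_A$ off $T$.

Let $\tilde w_A$ be its restriction to those points of $Y_A'\setminus T$ in slice $t_A-s$ where $w_A\le\sqrt\delta$. By (H1)–(H3),
$$\sum_A(w_A-\tilde w_A)(U\setminus T)\le(3\delta+\sqrt\delta)n\le4\sqrt\delta\,n.$$
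Put $\alpha=n^{-1}\mathbb E_\nu\sum_A\tilde w_A(U_A)$. We show that both small and large $\alpha$ force $\Xi$ to be large.

*Step 1: small $\alpha$.* Let $M>0$ and $g_A=\log(1+Mv_A)$. Put
$$\psi_A(e)=1_{I_A}(e)\,\frac{M\,(v_A(\sigma e)-v_A(e))}{1+Mv_A(e)}\in(-1,1).$$
This vanishes off gates and changes sign when the gate of $e$ is switched. If both points of a gate lie in $U_A$, their values cancel. Let $S_j=\sum_A\sum_{e\in U_A}\psi_A(e)^j$ for $j=1,2$.

On $\mathcal A$ we have $\sigma U_A=(U_A\setminus T)\cup A$, so
$$\sum_{e\in U_A}g_A(\sigma e)=|A|\log(1+M)+\sum_{e\in U_A\cap I_A}g_A(e).$$
Off $I_A$ we have $g_A(\sigma e)\le2Mw_A(e)$. On $I_A$ we have $g_A(\sigma e)-g_A(e)=\log(1+\psi_A)\le\psi_A-\psi_A^2/4$. Hence
$$n\log(1+M)\le\mathbb E_\nu[S_1-S_2/4]+2M(\alpha+4\sqrt\delta)n.\tag{3}$$

Give each set $A^+$ an independent uniform time $\upsilon_A\in[0,1]$, and give one more to the set of remaining pins. Follow the paths from these sets in order of their times, using a fixed order within each set. Call a point of a gate *fresh* if it is reached before its partner. With $\phi_A=(1-2\upsilon_A)/12$, put
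$$\Phi=\sum_A\ \sum_{e\in U_A\text{ fresh}}\big(\phi_A\psi_A(e)-\tfrac12\phi_A^2\psi_A(e)^2\big).$$

Take $T'=T\cup\bigcup Y_A'$. Switching a gate contained in $T'$ preserves $\Sigma_{T'}$. Under $\mu_{T'}$ these gates are therefore independent fair coins, given all the others. Since $\cosh x\le e^{x^2/2}$, we get $\mathbb E_{\mu_{T'}}e^\Phi\le1$.

Now fix $\sigma\in\mathcal A$ and average over the times. Every point of $U$ lies on some path.

- If the partner of $e\in U_A$ is also in $U_A$, freshness does not depend on the times, and $\mathbb E\phi_A=0$.
- Otherwise $e$ is fresh with conditional probability $1-\upsilon_A$, and $\mathbb E[\phi_A(1-\upsilon_A)]=1/72$.

Also $\frac12\phi_A^2\le1/288$. So the average of $\Phi$ is at least $(S_1-S_2/4)/72$. By (2) and (3),
$$\log(1+M)\le72(\Xi/n+2\delta)+2M(\alpha+4\sqrt\delta).\tag{4}$$

*Step 2: large $\alpha$.* Put $\kappa=\delta^{-1/4}$, so that $\kappa\tilde w_A\le1/\kappa$. Let $a_A=\kappa\tilde w_A$, except that all $a_A$ are set to zero at the points where $\kappa\sum_A\tilde w_A>\frac14$. There are at most $4\kappa n$ such points, so
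$$\mathbb E_\nu\sum_Aa_A(U_A)\ge(\kappa\alpha-4)n.$$

Independently give each point $e$ the label $A$ with probability $a_A(e)$, and no label with the remaining probability. Let $Z$ be the labelled set, so $\mathbb E|Z|\le\kappa n$. Let $\mathcal R$ count the $y\in Z$ for which $\pi_{T\cup Z}y$ has the same label as $y$.

For $\sigma\in\mathcal A$, cut the $n$ coloured paths greedily into at most $5\kappa n$ segments, each of $\sum_Aa_A$-mass at most $\frac12$. A segment $J\subset U_A$ contains exactly two labelled points, both labelled $A$, with probability at least $\frac14\big(a_A(J)^2-\sum_Ja_A^2\big)$. Cauchy–Schwarz and Jensen give
$$\mathbb E\mathcal R\ge\frac{(\kappa\alpha-4)_+^2}{20\kappa}\,n-\frac n4 .$$

For an upper bound, fix the labels. Lemma 1(a) and (H3) give $\mathbb E_{\mu_{T\cup Z}}\mathcal R\le\delta n$. Give the colours independent fair signs. Let $\chi$ be the sign of the label on $Z$, and zero on $T$. Averaged over the signs, the variable $S$ of Lemma 2 equals $\mathcal R$. Apply (2) to $\lambda(S-\mathbb E_{\mu_{T\cup Z}}S)$ with $\lambda=\kappa^{-1/2}$, and average over signs and labels:
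$$\mathbb E\mathcal R\le\delta n+\sqrt\kappa\,(\Xi+11n).$$

The two bounds give $\alpha\le C\kappa^{-1/4}(1+\Xi/n)$ with $C$ absolute. Taking $M=\kappa^{1/4}$ in (4) yields $\frac1{16}\log(1/\delta)\le C'(1+\Xi/n)$. This proves the proposition. ∎

## 4. Two a priori estimates

Partition $\mathbb Z/L\mathbb Z$ into intervals with lengths in $[r^2,2r^2]$. Their products are *blocks*. A *cell* is a block placed in a slice $t$ divisible by $r$. Cells form a $(d+1)$-dimensional torus, in which we measure distances between cells. The cells in one slice form a *layer*.

For a cell $Q$ in slice $t$, let $Q^j\subset\Lambda$ be the union of the blocks within distance $j$ of its block. A *strand* of $Q$ is a trajectory from slice $t-r$ to slice $t$ that starts in $Q^3$. Fix an integer $q$, which in §5 will depend only on $d$. Call $Q$ *regular* if:

**(R1)** None of the $2r$ slabs between slices $t-r$ and $t+r$ contains $r$ time-ordered marks whose edges form a walk meeting $Q^5$.

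**(R2)** Whenever fewer than $q$ strands are deleted, the remaining strands that end in $Q^1$ lie in one component of the graph in which two remaining strands are adjacent if they share a gate.

Under (R1), nearby trajectories move less than $r$ per slab. In particular, strands stay in $Q^4$.

**Lemma 4.** *For large $r$, under any $\mathbb P_T$, any $m$ given cells are all irregular with probability at most $e^{-crm}$.*

*Proof.* Regularity depends only on the marks over $Q^6$ in these $2r$ slabs. Among $m$ cells, at least $m/C$ have disjoint such regions. It suffices to prove the bound $e^{-cr}$ for one cell, conditionally on the outside of its region.

By (F1), condition (R1) fails with probability at most $r^CC^r/r!$.

For (R2), fix the starting points of the deleted strands. There are at most $r^{Cq}$ choices. For $0\le j\le r/2$, let $S_j$ be the box of sites at distance more than $2jr$ from the complement of $Q^3$. At slice $t-r+2j$, group the remaining strands into classes according to the gates shared so far. Let $n_j$ count the classes present in $S_j$.

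As long as (R1) has not failed, every site of $S_j$ is occupied by a strand, and the strands in $S_{j+1}$ come from $S_j$. Suppose $n_j\ge2$. For each class, take a shortest lattice path in $S_j$ from it to another class. Its interior contains only deleted strands, so its length is at most $q$.

By (F2), with conditional probability at least $c$, the next slab moves the first strand next to the second, and in the following slab they share a gate. The number of classes drops by at least half the number of classes that merge. Hence the expectation of $(n_j-1)1_{\{\text{(R1) has not yet failed}\}}$ contracts by a factor $1-c/2$ at each step.

Since $n_0\le r^C$ and $S_{r/2}\supset Q^1$, a union bound finishes the proof. ∎

For a set $V$ of points, consider the total number of jumps made in $s$ slabs by the trajectories started in $V$. Let $J(V,s)$ be its maximum over both time directions and over all choices of which marks are crosses.

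**Lemma 5.** *For $1\le s\le N/4$ we have $\mathbb P_T\big(J(V,s)>C_1s^2|V|\big)\le e^{-s|V|}$, where $C_1=C_1(d,\theta)$.*

*Proof.* Treat the two directions separately. Split $V$ between the two halves of the time circle, so that the relevant times are linearly ordered.

List in time order the marks across which some trajectory jumps. Each is used by at most $2s$ trajectories. Each lies on an edge at the position of a running trajectory, and these positions are determined by the earlier marks in the list. By (F1), the expected number of possible lists of length $j$ is at most $(Cs|V|)^j/j!$. Sum over $j\ge C_1s|V|/4$. ∎

For fewer than $N$ steps, the walk of §3 is a trajectory with independently resampled gates. So $J(V,s)$ also bounds the sum of the expected maximal displacements of the walks, or reversed walks, started in $V\cap U$.

## 5. The main estimate

**Proposition 6.** *For every $\varepsilon>0$ there are $D\ge10$ and $\beta_0$ such that the following holds for $\beta\ge\beta_0$ and $k\ge k_0(\beta,\varepsilon)$.*

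*Let $T_0\subset\Lambda$ have $k$ points, mutual distances at least $k^2$, and diameter $R\le e^{\sqrt k}$. Let $A_1,A_2,\dots\subset T_0$ be disjoint, with $|A_i|\le k/D$ and $n_0:=\sum|A_i|\ge k/D^2$. Then for any sets $A_i^+\subset T_0$,*
$$\mathbb P_{T_0}(\pi_{T_0}A_i^+=A_i\text{ for all }i)\le\varepsilon^{n_0}.$$

The proof occupies this section. Fix an integer $K\ge(8d+16)/c_0$ and put
$$\delta=r^{-K},\quad s=r^{2d+6}\delta^{-2},\quad D_1=rs^2/\delta,\quad \zeta=\delta/(rsD_1^d),$$
$$b=(s/\zeta)^2,\quad s'=b^3s,\quad D=r(bs')^2/\delta .$$
These are powers of $r$ whose exponents depend only on $d$, and $D\ge r^{40d}$. Define $q=q(d)$ by $r^q=D^{d+4}$. Take $r$ large in terms of $d,\theta,\varepsilon$, then $\beta\ge8rD$, then $k$ large.

### 5.1 Adding pins

In each layer fix a maximal $r^j$-separated set $\mathbb L_j$ of cells, for every $j\ge0$. A *0-tree* is a single cell, which is its root. A *$j$-tree* with root $Q\in\mathbb L_j$ is the union of two $(j-1)$-trees in the same layer, whose roots are within $3r^j$ of $Q$ and at least $r^j/2$ apart. It lies within $4r^j$ of its root.

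Call a set *∗-connected* if it is connected by steps of sup-distance 1. Induction on $j$ gives:

**(T1)** A $j$-tree has $2^j$ cells. At most $2^i$ of them lie in any set of diameter less than $r^{i+1}/4$.

**(T2)** At most $(Cr^{2d})^{2^j}$ $j$-trees have a given root.

**(T3)** If a ∗-connected subset $\Gamma$ of a layer has diameter at least $2r^j$, then every $Q\in\mathbb L_j$ at distance less than $r^j$ from $\Gamma$ is the root of a $j$-tree contained in $\Gamma$.

For (T3), take a cell of $\Gamma$ nearest to $Q$ and another cell of $\Gamma$ at distance exactly $r^j$ from that one. Approximate both by cells of $\mathbb L_{j-1}$.

Start with $T=T_0$ and no *recorded* cells. A cell $Q$ in slice $t$ is currently *bad* if either

- it is irregular and unrecorded, or
- it is regular and at least $q$ points of $Q^4\times\{t\}$ lie outside $U(T)$.

When measuring distances to cells, identify each pin with a nearest cell. A *witness* is a $j$-tree of bad cells, with $2^j\le\log R$, whose root is within $D^{2^j}$ of a current pin. That pin is its *parent*.

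To *add* a witness, record its irregular cells. For each of its regular cells $Q$, add to $T$ exactly $q$ points of $Q^4\times\{t\}$ outside $U(T)$. These points are chosen simultaneously and are distinct by (T1). They form one new colour $A=A^+$.

Let $B_i$ be the set of cells, in all layers, whose blocks are within distance $iR$ of a fixed block meeting $T_0$. In stage $i=1,2,\dots$, add witnesses contained in $B_{i+1}$, by a fixed rule, until none remains.

Define the *size* as $\bar n=n_0+qm$, where $m$ is the total number of cells in the added witnesses. Stop after the first stage $i$ during which the size at most doubles. Every witness cell gives a new recorded cell or new pins, so $2^{i-1}\le\bar n\le C(r,\beta)(iR)^d$. Hence $i\le R$.

The *tested* colours are the initial sets $A_1,A_2,\dots$ and the colours created before the last stage. Let $n$ be their total size. Each has at most $k/D$ pins, since $q\log R\le q\sqrt k$. Their pins, and those of $T_0$, lie within distance 4 of $B_i$.

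New pins never lie on loops through older pins. So on the event of Proposition 6, the final pin set $T$ satisfies
$$\pi_TA^+=A\quad\text{for every tested colour }A.\tag{5}$$

From now on $U=U(T)$, and $A$ ranges over tested colours. A cell is *good* if it is regular and not bad. Thus every non-bad cell is good or recorded.

### 5.2 A Hardy inequality

For $H:U\to\mathbb R$ put
$$\mathcal E(H)=\langle H,(I-p)H\rangle=\tfrac12\sum_{e,e'}p(e,e')\,(H(e)-H(e'))^2 .$$

**Lemma 7.** *Suppose at most $n$ cells are recorded. Let $H_A:U\to[0,1]$ vanish on $T_0\setminus A$, with $\mathcal E(H_A)\le b'|A|$ and $\sum_AH_A\le b'$. Let $H_A^*(z,t)$ be the maximum of $H_A$ over the good cells of layer $t$ within $D/2$ of $z$, or zero if there are none. Then*
$$\sum_A\sum_{z\in A}\sum_tH_A^*(z,t)^2\le r^{2d+3}b'n.$$

*Proof.* *Coarse-graining.* Choose a point $e_Q\in U$ in each good cell. For $H=H_A$, put $\hat H(Q)=H(e_Q)$ on good cells and $\hat H(Q)=0$ on recorded cells.

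For non-bad $Q$, let $\mathcal E_Q$ be the sum of $(\hat H(Q)-\hat H(Q'))^2$ over its non-bad nearest neighbours $Q'$. If $Q$ is good, add $\max_{e\in Q\cap U}(H(e)-\hat H(Q))^2$. Put $\mathcal E_Q=0$ for bad $Q$, and $\hat{\mathcal E}(H)=\sum_Q\mathcal E_Q$.

Fewer than $q$ strands of a good cell lie outside $U$. By (R1) and (R2), any two points of $U$ in the same or neighbouring good cells are joined, within a bounded number of cells, by a path in the undirected graph of $p$. It has at most $Cr^{2d+1}$ edges. Pairs involving recorded cells contribute at most $Cb'n$ in total, because $\sum_AH_A^2\le b'$. Hence
$$\sum_A\hat{\mathcal E}(H_A)\le Cr^{2d+1}b'n.\tag{6}$$

*Bad clusters.* A *cluster* is a ∗-component of the bad cells of $B_{i+1}$ in one layer. Put $\gamma=1/(20d)$. No witness remains. For the largest allowed $j$ we have $D^{2^j}\ge R^3$, which exceeds all relevant distances. So by (T3), every cluster has diameter less than $2r^j\le R^\gamma$.

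Fix a cell $Q$ within $D/2$ of a tested pin or of $T_0$. It is not bad. Suppose a cluster in its layer has diameter in $[2r^j,2r^{j+1})$. By (T3), all its cells are at distance at least $D^{2^j}-r^j-D/2\ge D^{2^j}/3$ from $Q$. Since $D\ge r^{40d}$,
$$\text{a cluster in this layer with a cell at distance $\varrho$ from $Q$ has diameter at most }\varrho^\gamma.\tag{7}$$

*Detours.* Clusters are much smaller than the torus, so we may view each in $\mathbb Z^d$. The *hull* of a cluster $\Gamma$ is the complement of the infinite nearest-neighbour component of $\Gamma^c$. A cell is *outer* if it lies in no hull. By (7), $Q$ is outer.

We use the following fact [K, Lemma 2.23; T]: for finite ∗-connected $\Gamma\subset\mathbb Z^d$, the sites outside its hull that are ∗-adjacent to $\Gamma$ form a nearest-neighbour connected set.

(i) A path between outer cells of a layer can be rerouted to avoid all clusters, using only cells ∗-adjacent to clusters that it meets. Indeed, for each such cluster, replace the stretch from the first to the last visit by a path in this boundary set.

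(ii) Every connected subset of a layer with diameter greater than $R^\gamma$ contains an outer cell. Indeed, take a cluster $\Gamma$ with a largest hull among those meeting the set. The set contains a cell outside that hull and adjacent to $\Gamma$. The 1-neighbourhood of $\Gamma$ is connected and avoids the other clusters. So any other hull containing this cell would strictly contain the hull of $\Gamma$, which is impossible.

Let $B$ be the cube of blocks within $(i+\frac12)R$ of the central block. It may be the whole torus. For $x\in B$, choose an outer cell $x_t$ in each layer $t$, within $2R^\gamma$ of $x$.

The cells $x_t$ and $x_{t+r}$ are joined by non-bad cells within $CR^\gamma$ of $x$. To see this, use (i) to join $x_t$ to another outer cell at distance between $2R^\gamma$ and $4R^\gamma$. By (ii), the copy of this path in the next layer contains an outer cell. By (i), that cell is joined to $x_{t+r}$.

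*Random paths.* Choose $x$ uniformly in $B$. Follow a lattice approximation of the segment from $Q$ to $x$ in the layer $t$ of $Q$, continue to $x_t$, and reroute by (i). Then continue through the layers to $x_0$, and erase loops.

The segment visits a given cell at distance $\varrho\ge1$ with probability at most $C\varrho^{1-d}$. By (7), the final path visits $Q'\in B_{i+1}$ with probability at most
$$C(1+|Q-Q'|)^{1-d+1/20}\,1_{\{Q'\text{ in layer }t\}}+CR^{1/20}/|B| .$$
Since $d\ge3$, we have $\sum_{y\in\mathbb Z^d}(1+|y|)^{2-2d+1/10+1/2}<\infty$. Also $CNR^{1/10}/|B|\le1/k$ for large $k$. Let $\bar H$ be the average of $\hat H(x_0)$. Cauchy–Schwarz gives
$$(\hat H(Q)-\bar H)^2\le C\sum_{Q'\text{ in layer }t}\frac{\mathcal E_{Q'}}{(1+|Q-Q'|)^{1/2}}+\frac{\hat{\mathcal E}(H)}k.\tag{8}$$

*Summation.* If $S$ is $T_0$ or a tested colour, then for every cell $Q'$,
$$\sum_{z\in S}\ \max_{|Q-z|\le D/2}(1+|Q-Q'|)^{-1/2}\le Cr.\tag{9}$$
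For subsets of $T_0$, the pins are at least $k^2/(3r^2)$ cells apart, so all terms but one are at most $Cr/k$. For the other colours use (T1), the bound $\log_rD\le C$, and $\sum_j2^jr^{-j/2}\le C$.

The function $H$ vanishes at $k/2$ or more pins of $T_0$, and $\hat H(Q)^2\le\mathcal E_Q$ at their cells. Summing (8) over these cells gives $\bar H^2\le Cr\hat{\mathcal E}(H)/k$.

Now sum (8) over the cells attaining $H_A^*(z,t)$. There are at most $(D+1)|A|\le2k$ relevant pairs $(z,t)$. By (9),
$$\sum_{z\in A}\sum_tH_A^*(z,t)^2\le Cr\,\hat{\mathcal E}(H_A).$$
Together with (6), this proves the lemma. ∎

### 5.3 Verifying (H1)–(H3)

Let $V_1$ be the set of tested pins. Let $V_2$ be the set of points that precede a tested pin by $1$ to $s$ slices and are within $D_1+1$ sites of it. Then $n\le|V_2|\le bn$. Assume that at most $n$ cells are recorded and that
$$J(V_1,s)\le C_1s^2n,\qquad J(V_2,2s')\le4C_1s'^2|V_2|.\tag{10}$$

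Let $Y_A$ consist of the points $e\in U$ in slices $t_A-j$, $1\le j\le s$, that are within $D_1$ sites of $A$ and have $p^j(e,A)\ge\zeta$, together with their gate partners. Partners have the same value of $p^j(\cdot,A)$. Assign each point of $Y_A$ to a pin of $A$ within $D_1+1$ sites. Each pin receives at most $b$ points.

**(H1).** By (10), reversed walks that move more than $D_1$ sites contribute at most $C_1s^2n/D_1$. Nearer points with $p^j(e,A)<\zeta$ contribute at most $\zeta s(3D_1)^dn$. The total is at most $C\delta n/r$.

**(H2).** The functions $f_A$ satisfy Lemma 7 with $b'=1$, since $f_A$ is harmonic on its support outside $A$. The $\ell^2$-norm of $f_A$ on slice $t_A-j$ is nonincreasing in $j$. So it suffices to bound the average of $\sum_A\sum_{e\in\text{slice }t}f_A(e)^2$ over the $W=s/r$ layers $t\in[t_A-s,t_A)$.

Bound one factor $f_A(e)$ by the total mass at $e$ of the reversed walks from $A$, which is at most 1. There are three contributions.

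- Walks that move more than $D_1$ sites give at most $C_1\delta n/r$.
- Recorded cells give at most $(2r^2)^dn/W\le\delta n/r$.
- The remaining walks are in good cells within $D/2$ of their pins. By Lemma 7 and Cauchy–Schwarz they give at most $n(r^{2d+3}/W)^{1/2}=\delta n/r$.

**(H3).** Let $H_A(e)$ be the probability that the walk from $e$ visits $Y_A\setminus T$ before $T$, counting step 0. Then $\mathcal E(H_A)\le|Y_A|\le b|A|$.

From any point of $\bigcup Y_A$, the walk hits $T$ within $s$ steps with probability at least $\zeta$. So it visits this union at most $s/\zeta$ times on average before hitting $T$. Each point lies in at most $s/\zeta$ of the sets $Y_A$. Hence $\sum_AH_A\le b$, and Lemma 7 applies with $b'=b$.

Consider the $W'=s'/r$ layers $t\in(t_A,t_A+s']$. A walk counted by $\rho_A(y)$ must pass each of them before returning to $Y_A$. So $\rho_A(y)$ is at most the expectation of $H_A$ at the first passage through layer $t$. Average over $t$, and sum over $A$ and $y$. Again there are three contributions.

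- Walks that move more than $D$ sites give at most $bJ(V_2,2s')/D\le4C_1\delta n/r$.
- By double stochasticity, the walks from $Y_A$ put mass at most $s$ on each point. So recorded cells give at most $(2r^2)^dsbn/W'\le\delta n/r$.
- Good cells give at most $bn(r^{2d+3}b/W')^{1/2}=\delta n/r$.

Thus (H1)–(H3) hold for large $r$.

### 5.4 The union bound

The *transcript* of the procedure is the unordered collection of added witnesses. For each witness it lists the parent, the tree, the recorded cells, the new pins, and whether it is tested.

Fix a transcript of size $\bar n$. We claim that it occurs together with the event of Proposition 6 with $\mathbb P_{T_0}$-probability at most $r^{-(2d+3)\bar n}$.

If at least $\bar n/(4q)$ cells are recorded, this follows from Lemma 4.

Otherwise the stopping rule gives $n\ge\bar n/2-\bar n/4=\bar n/4$, and at most $n$ cells are recorded. The sets $T,V_1,V_2$ and the colours are fixed by the transcript. By Lemma 5, (10) fails with probability at most $2e^{-sn}$.

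If (10) holds, then (5) holds and the network $U(T)$ admits sets $Y_A$ satisfying (H1)–(H3). This last property depends only on the network. Pass to $\mathbb P_T$ by (1), condition as in §3, and apply Proposition 3. The total probability is at most
$$2e^{-sn}+\bar\theta^{\bar n}\delta^{c_0n}\le r^{-(2d+3)\bar n},$$
which proves the claim.

It remains to sum over transcripts. By (T2), a given parent has at most $(D^{d+2}r^{(2d+1)q})^{2^j}$ possible witnesses with $2^j$ cells, counting all the listed data. Give each cell the weight $r^{-(2d+3)q}$. These witnesses then have total weight at most $(D^{-2}r^{-q})^{2^j}$.

Let $Z_h$ be the maximum, over pins, of the total weight of all families of descendants of depth at most $h$. Then $Z_0=1$ and
$$Z_{h+1}\le\exp\sum_{j\ge0}\big(D^{-2}r^{-q}Z_h^q\big)^{2^j}.$$
By induction, $Z_h\le e^{1/D^2}$. There are $k$ initial pins, so the sum over transcripts is at most
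$$e^{k/D^2}r^{-(2d+3)n_0}\le(e/r)^{n_0}\le\varepsilon^{n_0}.$$
This proves Proposition 6. ∎

## 6. A few pins cut the loops into small pieces

From now on, each statement holds for $\beta$ large in terms of $\eta\in(0,1)$, and then for $k$ or $L$ large in terms of $\beta$ and $\eta$. **The exponential rates do not depend on $\beta$.**

Call a $k$-point set $T\subset\Lambda$ *spread* if its mutual distances are at least $k^3$ and its diameter is at most $e^{k^{1/3}}$.

**Lemma 8.** *If $T$ is spread, then $\mathbb P(\#_T\ge\eta k)\le(e\bar\theta)^{-k}$. Moreover, for every event $\mathcal B$,*
$$\mathbb P(\mathcal B)\le e^{-k}+2\bar\theta^{2\eta k}\,\mathbb P_T(\mathcal B).$$

*Proof.* If $\#_T\ge\eta k$, then some $T'\subset T$ of size $\lceil\eta k\rceil$ has $\pi_{T'}=\mathrm{id}$. By (1) and Proposition 6 with singleton colours, this has probability at most $2^k\bar\theta^k\varepsilon^{\eta k}$. Choosing $\varepsilon$ small gives the first claim.

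By (1), $\mathbb P_T(\#_T\ge\eta k)\le e^{-k}$, so $\mathbb E_T\theta^{\#_T}\ge\frac12\bar\theta^{-\eta k}$. Now use $d\mathbb P/d\mathbb P_T=\theta^{\#_T}/\mathbb E_T\theta^{\#_T}$. ∎

The *arcs* of $T$ are the sets $\{\Pi x,\Pi^2x,\dots,\pi_Tx\}$ for $x\in T$. The *pieces* of $T$ are its $k$ arcs and the *remainder* $\Lambda\setminus U(T)$.

**Lemma 9.** *There is $c(\eta)>0$ with the following property. Let $T$ be spread, and let $Y\subset\Lambda$ be nonempty with $\operatorname{diam}(T\cup Y)\le e^{k^{1/3}}$. Suppose no ball of radius $k^3$ contains more than $|Y|/k^2$ points of $Y$. Then*
$$\mathbb P(\text{some piece of $T$ contains at least $\eta|Y|$ points of }Y)\le e^{-c(\eta)k}.$$

*Proof.* Take $D$ from Proposition 6 with $\varepsilon=\eta/(6\bar\theta)$, and let $m=\lfloor k/D\rfloor$. Sample $m$ independent uniform points of $Y$. On the stated event, with probability at least $(\eta/2)^m$, they lie in one piece and are $k^3$-separated from each other and from $T$.

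Fix such a separated set $Z$. If it lies in the remainder, then $\pi_{T\cup Z}Z=Z$. If it lies in one arc, then $\pi_{T\cup Z}(Z\setminus\{z\})=Z\setminus\{z'\}$ for some $z,z'\in Z$. By (1) and Proposition 6, the stated event has $\mathbb P_T$-probability at most
$$(2/\eta)^m(m^2+1)\,\bar\theta^m\varepsilon^{m-1}\le e^{-m}.$$
Apply Lemma 8 with a parameter $\eta'$ satisfying $2\eta'\log\bar\theta\le1/(2D)$. This gives the claim with $c(\eta)=1/(3D)$. ∎

**Lemma 10.** *Let $k=\lceil(\log\log L)^4\rceil$ and $T=\{jk^3\mathbf e_1:1\le j\le k\}$. There is $c_1=c_1(\eta)\in(0,1)$ such that*
$$\mathbb P(\text{some piece of $T$ has at least $\eta L^d$ sites})\le e^{-c_1k}.$$

*Proof.* Define $T_1$ in the same way with $k_1=\lceil(\log L)^4\rceil$. Choose $\eta_1\in(0,\frac12)$ so that at most $e^{c(\eta)k_1/4}$ subsets $T'\subset T_1$ have $|T'|\ge(1-\eta_1)k_1$.

Apply Lemma 9 to $(T,T_1)$ with parameter $\eta_1$, and to every such $(T',\Lambda)$ with parameter $\eta$. Outside an event of probability at most $e^{-c(\eta_1)k}+e^{-c(\eta)k_1/4}$, every piece of $T$ avoids some such $T'$, and all pieces of every such $T'$ have fewer than $\eta L^d$ sites. A piece of $T$ that avoids $T'$ is contained in a piece of $T'$. ∎

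## 7. Proof of the theorem

The set $T$ of Lemma 10 is so small that many of its translates are permuted by prescribed patterns of crosses. We now use only the crosses and forget the other marks.

Let $I=\{j\mathbf e_1:1\le j\le k^4\}$ and
$$F=\{\text{edges meeting }I\}\times[0,k^{-5}].$$
By (F1), $F$ is empty with probability $1-O(1/k)$.

Extend each permutation $\tau$ of $T$ by the identity. Write it as a nonempty word of at most $k^8$ adjacent transpositions of $I$. Choose a set $\mathcal W_\tau$ of configurations in $F$ that spell this word in time order, with Lebesgue measure exactly $e^{-k^9}$. This is possible because $k^{-5j}/j!\ge e^{-k^9}$ for $j\le k^8$. Say that $F$ holds a *mixer* if its configuration lies in $\bigcup_\tau\mathcal W_\tau$.

Inserting an element of $\mathcal W_\tau$ into an empty $F$ replaces $\Pi$ by $\Pi\tau$ and $\pi_T$ by $\pi_T\tau$. It leaves the pieces unchanged. This has two consequences.

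First, given a mixer and the configuration outside $F$, the permutation $\pi_T$ has the Ewens law, with weight $\theta^{\#\text{cycles}}$.

Second, for every $\Phi\ge0$ that depends only on the outside of $F$,
$$\mathbb E[\Phi;\text{ mixer}]=\kappa\,\mathbb E[\Phi\,\theta^{-\#_T};\ F\text{ empty}],\qquad \kappa=e^{-k^9}\theta(\theta+1)\cdots(\theta+k-1).\tag{11}$$

Take $m=\lfloor L/3\rfloor$ disjoint translates of $F$ in direction $\mathbf e_2$. Let $\mathcal N$ count those holding a mixer. Let $\mathcal N'$ count the mixers whose translate of $T$ has a piece with at least $\eta L^d$ sites.

Choose $\eta_2\in(0,1)$ with $\bar\theta^{\eta_2}\le e^{c_1/4}$. By (11), Lemma 10, and Lemma 8 with parameter $\eta_2$,
$$\mathbb E\mathcal N'\le m\kappa\big(e^{-3c_1k/4}+e^{-k}\big).$$

Put $a=m\kappa e^{-c_1k/2}$, which tends to infinity with $L$. Apply (11) at each translate, with $\Phi$ the indicator that the other translates hold at most $a$ mixers. Summing and using Lemma 8 again gives
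$$a+1\ge m\kappa\,e^{-c_1k/4}\big(\mathbb P(\mathcal N\le a)-o(1)\big).$$
Hence $\mathbb P(\mathcal N\le a)\to0$. Also $\mathbb E\mathcal N'/a\to0$. So with probability $1-o(1)$ a mixer exists, and for a uniformly chosen mixer all pieces have fewer than $\eta L^d$ sites.

Condition on the location of the chosen mixer and on the configuration outside it. The choice does not depend on which pattern the mixer holds. So the arcs are glued into cycles by an Ewens permutation.

By Kingman's representation [P, Chapters 2–3], the cycle partition of an Ewens permutation is obtained by sampling $(\xi_i)\sim\mathrm{PD}(\theta)$ and giving the elements independent labels with law $(\xi_i)$. Let $\ell_i'$ be the total size of the arcs labelled $i$, divided by $L^d$.

Suppose all pieces have fewer than $\eta L^d$ sites. Given $\xi$, the variable $\ell_i'$ then has mean in $[(1-\eta)\xi_i,\xi_i]$ and variance at most $\eta\xi_i$. The cycles in the remainder have total normalised size at most $\eta$. Decreasing rearrangement is a contraction in $\ell^2$, so
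$$\mathbb E\sum_i(\ell_i-\xi_i)^2\le\eta+2\eta^2+o(1)\qquad(L\to\infty).$$
Since $\eta$ was arbitrary, the theorem follows. ∎

## References

[BKN] V. Betz, A. Klippel, J. Nauth, *Improved bounds for connection probabilities in random loop models*, arXiv:2503.17857.

[BR] J. E. Björnberg, K. Ryan, *Exponential decay in O(n)-invariant quantum spin systems*, Ann. Henri Poincaré (2026), arXiv:2506.22254.

[ES] D. Elboim, A. Sly, *Infinite cycles in the interchange process in five dimensions*, arXiv:2211.17023.

[K] H. Kesten, *Aspects of first passage percolation*, Lecture Notes in Math. 1180, Springer, 1986.

[P] J. Pitman, *Combinatorial Stochastic Processes*, Lecture Notes in Math. 1875, Springer, 2006.

[S] O. Schramm, *Compositions of random transpositions*, Israel J. Math. 147 (2005), 221–243.

[T] Á. Timár, *Boundary-connectivity via graph theory*, Proc. Amer. Math. Soc. 141 (2013), 475–480.

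[U] D. Ueltschi, *Random loop representations for quantum spin systems*, J. Math. Phys. 54 (2013), 083301, arXiv:1301.0811.
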